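\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,microtype}
\usepackage[margin=27mm]{geometry}
\usepackage{enumitem,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}{Claim}
\theoremstyle{definition}\newtheorem{definition}[theorem]{Definition}
\newenvironment{claimproof}{\begin{proof}[Proof of the claim]}{\end{proof}}
\numberwithin{equation}{section}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\Hom}{\mathbf{Hom}}
\newcommand{\HC}{\mathrm{HC}}
\newcommand{\Col}{\operatorname{Col}}
\newcommand{\Boxx}{\operatorname{box}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\Bc}{\mathcal B}
\newcommand{\Dc}{\mathcal D}
\newcommand{\Fc}{\mathcal F}
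\newcommand{\Gc}{\mathcal G}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Rc}{\mathcal R}
\newcommand{\Uc}{\mathcal U}
\newcommand{\Xc}{\mathcal X}
\newcommand{\Yc}{\mathcal Y}
\newcommand{\Zc}{\mathcal Z}
\newcommand{\rr}{\mathfrak r}
\newcommand{\dd}{\mathfrak d}
\newcommand{\bd}{\mathbf d}
\newcommand{\rs}{{\upharpoonright}}
\newcommand{\cost}[1]{\langle #1\rangle}
\newcommand{\at}{^{\mathrm{at}}}
\newcommand{\df}{^{\mathrm{df}}}
\newcommand{\eps}{\varepsilon}
\setlist[enumerate]{itemsep=3pt,topsep=5pt}
\title{Reaping and domination do not suffice for Ramsey homogeneity:\\
$\rr=\dd=\aleph_1<\rr_\sigma$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\vspace{-2em}
\begin{abstract}
We study the cardinal invariants of the almost-homogeneity relations.
In arity one the invariant is the reaping number $\rr$, and in every
higher arity it is $\max\{\rr_\sigma,\dd\}$. Assuming a proper class of
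Woodin cardinals, we construct a model of ZFC in which
\[
 \rr=\dd=\aleph_1<\rr_\sigma=2^{\aleph_0}=\aleph_2.
\]
Thus Vojt\'a\v s's question whether $\rr=\rr_\sigma$ has a negative answer
at the least possible values. In this model no morphism, Borel or not,
leads from a finite sequential composition of unary stages and
domination stages to homogeneity for pairs.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $\Hom^r_m$ be the relation whose challenges are the $m$-colorings of
$[\N]^r$ and whose responses are the infinite sets that become
homogeneous after finitely many points are deleted. Its \emph{norm} is
the least size of a family containing a response to every challenge.
For $m\ge2$, the norm of $\Hom^1_m$ is the reaping number $\rr$, the
least size of a family of infinite sets that no single set splits. For
$r,m\ge2$, the norm is
\[
 \mathfrak{hom}=\max\{\rr_\sigma,\dd\}
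\]
by a theorem of Blass~\cite{BlassHandbook}. Here $\dd$ is the dominating
number, and $\rr_\sigma$ is the least size of a family of infinite sets
such that, for every sequence $\langle x_j:j\in\N\rangle$ of subsets of
$\N$, some member of the family is split by no $x_j$.

Borel morphisms separate these relations sharply. Mildenberger
\cite{Mildenberger} separated the unary ones. Goto~\cite{Goto} classified
the one-stage Borel morphisms in all arities and showed that
$\Hom^3_2$ needs exactly three stages of $\Hom^2_2$. Such results do not
decide whether the norms can differ. The central question about the
norms, due to Vojt\'a\v s, is whether $\rr=\rr_\sigma$; see
\cite{Brendle,BlassHandbook}.

A model of $\rr=\aleph_1<\rr_\sigma$ must meet strong restrictions.
Aubrey~\cite{Aubrey} proved that
$\min\{\rr,\dd\}=\min\{\rr_\sigma,\dd\}$, and Brendle and Just
(see~\cite{Brendle}) proved that
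\begin{equation}\label{eq:BJ}
 \rr_\sigma\le\max\{\operatorname{cf}([\rr]^{\aleph_0}),
 \operatorname{non}(\mathcal M)\},\qquad
 \rr_\sigma\le\operatorname{cf}([\mathfrak u]^{\aleph_0}).
\end{equation}
So the model must have $\dd=\aleph_1<\operatorname{non}(\mathcal M)$,
together with the inequality $\rr<\mathfrak u$ whose consistency is due to
Goldstern and Shelah~\cite{GS}. We obtain such a model.

\begin{theorem}\label{thm:overview}
Assume that there is a proper class of Woodin cardinals. There is a
$\sigma$-closed partial order $\PP\in L(\R)$ such that every
$\PP$-generic extension of $L(\R)$ has the following properties.
\begin{enumerate}
\item (Theorem~\ref{thm:main}) It satisfies ZFC and
\[
 \rr=\dd=\aleph_1<\rr_\sigma=\mathfrak{hom}=2^{\aleph_0}=\aleph_2.
\]
\item (Corollary~\ref{cor:stages}) It contains no morphism to $\Hom^2_2$
from any finite sequential composition of relations $\Hom^1_m$ and the
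domination relation.
\end{enumerate}
\end{theorem}

The large cardinals enter only through Lemma~\ref{lem:capture}. We do
not know whether the consistency of $\rr=\aleph_1<\rr_\sigma$ follows
from that of ZFC alone.

The forcing is modeled on Woodin's $\PP_{\max}$~\cite{Woodin}, which
Shelah and Zapletal~\cite{SZ} adapted to keep chosen cardinal invariants
small. A condition is a countable well-ordered stack of countable
iterable models. Each model comes with an outside sequence
$\langle x_j\rangle$ such that every infinite set in the model is split
by some $x_j$, and this remains true as the model is iterated. That
gives $\rr_\sigma>\aleph_1$. The invariant we preserve, called tightness,
is a measure version of the hitting properties used for Laver forcing
by Dow~\cite{Dow} and in computability theory by Liu~\cite{Liu}.

Most of the work goes into $\rr=\aleph_1$. Given $X\subseteq\N$, we must
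put an infinite subset of $X$ or of its complement into the lowest
model, while respecting every sequence in the stack. We use two kinds
of step. A \emph{preparation} adds many disjoint regions of $\N$, and
confines to each region the information about $\langle x_j\rangle$ that
its points of $X$ give away. A later \emph{selection} picks points of
$X$ along a generic path of regions. A random choice made between the
two steps leaves infinitely many $x_j$ free on the selected set.

We identify sets with their characteristic functions, and write $\HC$
for the hereditarily countable sets. Stronger conditions are smaller.

\section{Tightness lemmas}\label{sec:tight}

We introduce tightness and show how to preserve it along a Laver
generic branch. Throughout this section, $M$ is a countable transitive
model of ZFC and $P\in M$. We fix a nonempty family
$\Dc\subseteq\mathcal P(P)\cap M$ closed under finite unions. Neither
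$\Dc$ nor the sets called $C$ need belong to $M$.

\subsection{Tight sets}

A \emph{measure} is a finitely additive function
$\nu:\mathcal P(P)\cap M\to[0,\infty)$ belonging to $M$. Sets and
families of measures are assumed to belong to $M$ and to have bounded
total mass. Their topology is that of pointwise convergence. The atomic
part $\nu\at(C)=\sum_{p\in C}\nu(\{p\})$ is defined for every
$C\subseteq P$, and $\nu\df=\nu-\nu\at$ is the diffuse part. Put
\[
 \nu\cost C=\sup_{D\in\Dc}\nu\df(D)+\nu\at(C).
\]
This is additive in $\nu$ and monotone in $C$. We write $\nu\rs R$ for
the measure $Y\mapsto\nu(Y\cap R)$.

\begin{definition}
A set $C\subseteq P$ is \emph{tight over $M$} if
$\inf_{\nu'\in\Fc}\nu'\cost C\le\nu\cost C$ whenever the measure $\nu$
lies in the closure of a set $\Fc$ of measures.

Let $u\in M$ be an ultrafilter of $M$ on a set $I$. A proper filter
$\Gc\supseteq u$, not necessarily in $M$, \emph{controls} $C$ if
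$\limsup_{d\to\Gc}\nu_d\cost C\le\nu\cost C$ for every family
$\langle\nu_d:d\in I\rangle$ with $u$-limit $\nu$.
\end{definition}

\begin{lemma}\label{lem:control}
Let $u$ and $I$ be as above.
\begin{enumerate}
\item Suppose that $\Gc$ controls $C$, that $C_d\to C'$ pointwise along
$\Gc$, and that, for some finite $F_0$, we have
$C_d\subseteq C\cup F_0$ for $\Gc$-most $d$. Then
$\limsup_{\Gc}\nu_d\cost{C_d}\le\nu\cost{C'}$ whenever
$\nu=\lim_u\nu_d$.
\item Let $\mathcal N$ be a set of functions $I\to[0,\infty)$ that
contains $0$ and is closed under sums. Suppose that whenever $E\in u$,
$f\in\mathcal N$, $\eta>0$ and $\nu=\lim_u\nu_d$, some $d\in E$ has
$\nu_d\cost C<\nu\cost C+\eta$ and $f(d)<\eta$. Then some filter $\Gc$
controls $C$ and has $\lim_\Gc f=0$ for all $f\in\mathcal N$.
\item If $C$ is tight, then every $u$ extends to a filter controlling
$C$, and every set almost contained in $C$ is tight.
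\end{enumerate}
\end{lemma}
\begin{proof}
Let $\nu=\lim_u\nu_d$ and $\eta>0$. Choose a finite $F\supseteq F_0$ with
$\nu\at(P\setminus F)<\eta/4$, and $D\in\Dc$ with
$\nu\df(D)>\nu\cost\varnothing-\eta/4$. Put $R=P\setminus(F\cup D)$. Then
$(\nu\rs R)\cost P<\eta$. For every $C''\subseteq P$,
\[
 \nu_d\cost{C''}\le
 \nu_d(C''\cap F)+\nu_d(D\setminus F)+(\nu_d\rs R)\cost{C''}.
\]
Hence, for $u$-most $d$ and all $C''$,
\begin{equation}\label{eq:split}
 \nu_d\cost{C''}\le\nu\cost{C''\cap F}+(\nu_d\rs R)\cost{C''}+\eta.
\end{equation}

For (1), $\Gc$-most $d$ satisfy $C_d\cap F=C'\cap F$ and
$(\nu_d\rs R)\cost{C_d}\le(\nu_d\rs R)\cost C<\eta$.

For (2), we check the finite intersection property. Given $k$ families
$\langle\nu^i_d\rangle$, choose $R_i$ as above and apply the hypothesis
to $\sum_i\nu^i_d\rs R_i$. Inside any given member of $u$, we obtain $d$
with $f(d)<\eta$ and $\nu^i_d\cost C\le\nu^i\cost C+(k+2)\eta$ for all
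$i$.

For (3), use (2) with $\mathcal N=\{0\}$. Then apply (1) to an
ultrafilter on $\Fc$ converging to $\nu$.
\end{proof}

\subsection{Ultrafilter trees}

An \emph{ultrafilter tree} in $M$ is a tree $T$ of finite sequences with
an ultrafilter $u_t$ on the set $\{d:t^\frown d\in T\}$ of \emph{moves} at
each node. Its Laver forcing consists of the subtrees with a stem above
which every node $t$ keeps $u_t$-most moves. We use two standard facts;
see~\cite{JS} for trees on $\N$.
\begin{itemize}
\item Every sentence is decided by a condition with any prescribed stem
$t$. We say that $t$ \emph{purely forces} the sentence or its negation.
\item A branch $\bd$ is generic if and only if, for every function
$t\mapsto E_t\in u_t$ in $M$, we have $\bd(n)\in E_{\bd\rs n}$ for almost
all $n$.
\end{itemize}
The usual proof works for any set of moves. Given a dense open set,
give rank $0$ to the stems of its members, and rank at most $\alpha$ to
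a node $t$ if $u_t$-most of its successors have rank below $\alpha$.
Every node has a rank, and both facts follow by induction on it.

Let $\dot\nu$ name a measure of bounded mass, and let $\dot V$ name a
subset of $P$. For $Y\in M$, let $\nu_t(Y)$ be the supremum of the $c$ such
that $t$ purely forces $\dot\nu(Y)\ge c$. Let $V_t$ be the set of points
that $t$ purely forces into $\dot V$. Then $\nu_t$ is a measure of $M$,
and
\[
 \nu_t=\lim_{d\to u_t}\nu_{t^\frown d},\qquad
 V_t=\lim_{d\to u_t}V_{t^\frown d}.
\]
Along a generic branch, $\nu_t(Y)$ converges to the actual value
$\nu(Y)$. If $\dot\nu$ is forced to be diffuse, every $\nu_t$ is diffuse.

A \emph{rule} is a function $t\mapsto E_t$ of one of two kinds. The first
kind are the functions in $M$ with $E_t\in u_t$. For the second kind, let
$\dot\nu$ name a diffuse measure. For each node $s$ fix $D_s\in\Dc$ with
$\nu_s(D_s)>\nu_s\cost\varnothing-2^{-|s|}$, and let $E_t$ consist of the
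moves $d$ such that
\begin{equation}\label{eq:rule}
 \nu_{t^\frown d}\cost\varnothing<\nu_t\cost\varnothing+2^{-|t|},
 \qquad
 \nu_{t^\frown d}(D_s)>\nu_t(D_s)-2^{-|t|}\quad(s\subseteq t).
\end{equation}
In our applications $D_s$ is the least such set in a given
well-ordering.

Let $\Rc(T)$ be the set of pairs $(\bd,\tau)$, where $\bd$ is a branch and
$\tau$ assigns to each rule $E$ a number such that
$\bd(n)\in E_{\bd\rs n}$ for all $n\ge\tau(E)$. This is a closed subset
of a countable product of countable discrete sets, and all its branches
are generic. If $O$ is a neighborhood of $(\bd,\tau)$, there is a finite
set $\mathcal E$ of rules with the following property for all long
$t\subseteq\bd$. Every branch through $t$ that obeys $\mathcal E$ from $t$
on, and each rule eventually, is the branch of a point of $O$.

\begin{lemma}[Continuity]\label{lem:cont}
Each sentence of the forcing language holds on a clopen subset of
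$\Rc(T)$. For all $\dot\nu$, $\dot V$ and $C\subseteq P$, the value
$\nu\cost{C\cap V}$ is continuous on $\Rc(T)$, and it equals the limit of
$\nu_t\cost{C\cap V_t}$ as $t$ runs along $\bd$.
\end{lemma}
\begin{proof}
Keeping the moves that do not change the pure decision of a sentence is
a rule $E$. The truth value is therefore determined by
$\bd\rs\tau(E)$.

For the second assertion, treat the two parts of $\dot\nu$ separately.
If $\dot\nu$ is diffuse and $\bd$ obeys \eqref{eq:rule} from $n$ on, then
$|\nu\cost\varnothing-\nu_{\bd\rs n}\cost\varnothing|\le3\cdot2^{-n}$.
If $\dot\nu$ is atomic, take a finite $F$ with $\nu(P\setminus F)<\eta$.
One sentence states this inequality, specifies $V\cap F$, and specifies
$\nu\rs F$ up to $\eta$. That sentence holds on a neighborhood and is
purely forced by all long $t\subseteq\bd$.
\end{proof}

Let $T'\subseteq T$ be a subtree all of whose nodes are comparable with
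a given node $t_0\in T'$. It need not belong to $M$. Say that
$(C,\dot V)$ is \emph{served} at a node $t\supseteq t_0$ of $T'$ if
$C\cap V_t$ is tight over $M$ and there is a proper filter
$\Gc\supseteq u_t$, containing $\{d:t^\frown d\in T'\}$, such that
\begin{equation}\label{eq:served}
 \limsup_{d\to\Gc}\nu_d\cost{C\cap V_{t^\frown d}}
 \le\nu\cost{C\cap V_t}
 \qquad\text{whenever }\nu=\lim\nolimits_{u_t}\nu_d.
\end{equation}

\begin{lemma}[Preservation]\label{lem:preserve}
Suppose that $(\varnothing,\check P)$ is served at every node
$t\supseteq t_0$ of $T'$. Let $\Zc\subseteq\Rc(T)$ be the closed set of
points whose branch lies in $T'$.
\begin{enumerate}
\item For any finite set of rules, $\Zc$ has a point whose branch obeys
them from $t_0$ on.
\item If $(C,\dot V)$ is served at all sufficiently long nodes of $T'$,
then $C\cap V$ is tight over $M[\bd]$ for comeager many points of $\Zc$.
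\end{enumerate}
\end{lemma}
\begin{proof}
A filter $\Gc\supseteq u_t$ satisfying \eqref{eq:served} contains $E_t$ for
every rule $E$. So we can build a branch of $T'$ one move at a time,
obeying more and more rules. This proves (1).

For (2), fix $\eta>0$ and names such that $\dot\nu$ is forced to lie in
the closure of $\dot\Fc$. Consider the set of points at which some
$\nu'\in\Fc$ has $\nu'\cost{C\cap V}<\nu\cost{C\cap V}+3\eta$. It is open by
Lemma~\ref{lem:cont}. There are only countably many names, so it
suffices to show that this set is dense in $\Zc$.

Take a point of $\Zc$, and let $c$ be the value of $\nu\cost{C\cap V}$
there. Take a neighborhood $O$ on which this value exceeds $c-\eta$.
Choose a long node $t$ on its branch with
$\nu_t\cost{C\cap V_t}<c+\eta$. By fullness, $\nu_t$ is in the closure of
the set of all $\nu'_t$, where $\dot\nu'$ is forced to belong to $\dot\Fc$.
Since $C\cap V_t$ is tight, one such name has
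$\nu'_t\cost{C\cap V_t}<c+\eta$. Build a branch above $t$ as in (1),
staying in $O$, and use \eqref{eq:served} to keep this last inequality at
every node. At the resulting point,
$\nu'\cost{C\cap V}\le c+\eta<\nu\cost{C\cap V}+2\eta$.
\end{proof}

\section{The forcing}\label{sec:forcing}

We define $\PP$ and prove its closure properties. This section and the
next two use only ZFC.

\subsection{Layers and conditions}

A \emph{ground} is a countable transitive model $N$ of ZFC with a
distinguished normal measure on a cardinal $\kappa$, all of whose
iterated ultrapowers are well-founded. It also has a distinguished
well-ordering of $V^N_{\kappa+\omega}$, which we use for canonical choices
in $N$ and in its generic extensions.

Put $P_0=\{(j,n)\in\N^2:j<n\}$. A \emph{slot} is a triple
\[
 o=(\gamma,s,\langle b_i,j_i:i<|s|\rangle),
\]
where $\gamma<\omega_1$ is its \emph{date}, $s\in\N^{<\N}$, the $b_i$ are
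pairwise disjoint finite subsets of $\N$, and $j_i\in b_i$. Let
$\Sigma_\delta$ be the set of slots with date below $\delta$.

A condition will have a height, a set of layers, and a set of promises.
The definitions in this subsection form one recursion on rank. The
operation $\inf$ is described after Definition~\ref{def:condition}.

\begin{definition}
A \emph{layer} $\ell$ consists of the following data.
\begin{enumerate}[label=(L\arabic*)]
\item A ground $N$, an $N$-generic $G\subseteq\Col(\omega,{<}\kappa)$, and
an $N[G]$-generic filter $H\subseteq\PP\cap\HC^{N[G]}$ whose members have
heights cofinal in $\kappa$. The \emph{model} of $\ell$ is $M=N[G][H]$.
Put $\ell^-=\inf H$, and let $\Bc^\ell$ be the set of promises of
$\ell^-$.
\item A sequence $x=\langle x_j:j\in\N\rangle$ in $2^\N$.
\item For each $\gamma<\kappa$, a number $m_\gamma$ and a family in $M$ of
pairwise disjoint \emph{regions} $Z_o\subseteq\N$, indexed by the slots
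of date $\gamma$. For such a slot put $J_o=\{j_i:m_\gamma\le i<|s|\}$.
\item A nonempty family $\Dc\subseteq\mathcal P(P_0)\cap M$, closed under
finite unions, each member of which is disjoint from $J\times\N$ for some
$J\in\Uc^\ell$. Here $\Uc^\ell$ is the least Ramsey ultrafilter of $N[G]$
if $\ell^-$ has no layers. Otherwise it is the ultrafilter of the lowest
layer of $\ell^-$.
\end{enumerate}
\end{definition}

The members of $\Dc$ record where $x$ may have stopped splitting. For a
finite partial function $\eps$ from $\N$ to $2$ and a finite
$w\subseteq\Sigma_\kappa$, put
\[
 C_{\eps,w}=\{(j,n)\in P_0:j\in\dom\eps,\ x_j(n)\ne\eps(j),\
 \forall o\in w\,(n\in Z_o\Rightarrow j\in J_o)\}.
\]

\begin{definition}
A \emph{test} of $\ell$ is a tuple $\theta=(\eps,w,\Fc,\nu,c)\in M$ with
the following properties. The set $\Fc$ is a bounded set of pairs
$(\nu',\mu)$, where $\nu'$ is a measure on $P_0$ and $\mu$ is an atomic
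measure on $w\times\N$. For every neighborhood of the measure $\nu$, every
$B\in\Bc^\ell$ and every $\eta>0$, some pair has $\nu'$ in that
neighborhood and $\mu(B)<\eta$. Finally, $c>\nu\cost{C_{\eps,w}}$ is
rational. Put
\[
 \Yc_\theta=\{\mu:(\nu',\mu)\in\Fc\text{ for some $\nu'$ with }
 \nu'\cost{C_{\eps,w}}<c\}.
\]
A set $B\subseteq\Sigma_\kappa\times\N$, not necessarily in $M$,
\emph{passes} $\theta$ if $\inf_{\mu\in\Yc_\theta}\mu(B)=0$, where
$\inf\varnothing=\infty$. It is \emph{avoidable for $\ell$} if it passes
every test. It is avoidable for a set of layers if it is avoidable for
each of them and all its sections $\{n:(o,n)\in B\}$ are coinfinite.
\end{definition}

In particular, $\varnothing$ is avoidable for $\ell$ exactly when all the
sets $C_{\eps,w}$ are tight over $M$.

A layer $\ell'$ \emph{extends} $\ell$ if $\ell'=\ell$, or if the following
hold. The ground $N'$ is a proper iterate of $N$, and the iteration map
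lifts to $\iota:M\to M'$ with $\iota(G)=G'$ and $\iota(H)=H'$. The data
in (L2) and (L3) are retained, $\Dc\subseteq\Dc'$, and
\begin{equation}\label{eq:narrow}
 \sup_{D\in\Dc'}\iota(\nu)(D)=\sup_{D\in\Dc}\nu(D)
 \qquad\text{for every diffuse }\nu\in M.
\end{equation}
Then $\iota$ preserves the values $\nu\cost{C_{\eps,w}}$. Hence $\theta$ is
a test if and only if $\iota(\theta)$ is, and
$\Yc_\theta\subseteq\Yc_{\iota(\theta)}$.

\begin{definition}\label{def:condition}
A \emph{condition} $p\in\PP$ consists of a height $\delta<\omega_1$, a
countable set of layers with $\kappa=\delta$, and a countable set of
\emph{promises} $B\subseteq\Sigma_\delta\times\N$, such that:
\begin{enumerate}[label=(P\arabic*)]
\item For each layer $\ell$ of $p$, the layers and promises of $\ell^-$ are
layers and promises of $p$. Of two distinct layers of $p$, one is a layer
of $\ell^-$, where $\ell$ is the other.
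\item The promises include all finite subsets of $\Sigma_\delta\times\N$
and are closed under finite unions. Each promise is \emph{avoidable at
$p$}, that is, avoidable for the set of layers of $p$.
\end{enumerate}
Put $q\le p$ if the height of $q$ is at least that of $p$, every promise of
$p$ is a promise of $q$, and every layer of $p$ is extended by a layer of
$q$.
\end{definition}

Let $\mathcal K$ be a downward directed set of conditions. The height of
$\inf\mathcal K$ is the supremum of the heights, and its promises are
those occurring in $\mathcal K$. It has one layer for each sequence $x$
occurring in $\mathcal K$, namely the direct limit of the layers carrying
$x$, with the union of their data (L3) and (L4).

Being a ground is a $\Pi^1_2$ property. Each model $N[G\rs\gamma]$ with
$\gamma<\kappa$ embeds elementarily in a transitive model containing
$\omega_1$. So $N[G]$ is $\Sigma^1_2$-correct by Shoenfield absoluteness.
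By induction on rank, $\PP\cap\HC^{N[G]}=\PP^{N[G]}$, and $\ell^-\in M$.

\subsection{Basic properties}

\begin{lemma}[Splitting]\label{lem:split}
If $\varnothing$ is avoidable for $\ell$, then every infinite
$Y\subseteq\N$ in $M$ is split by some $x_j$. In particular, $x\notin M$.
\end{lemma}
\begin{proof}
In $M$, take a nonprincipal ultrafilter containing $Y$, and let $\nu_j$ be
its copy on the row $\{j\}\times\N$, viewed as a two-valued measure. Let
$\nu$ be the limit of the $\nu_j$ along an ultrafilter extending
$\Uc^\ell$. By (L4), $\nu\cost\varnothing=0$. Since $\varnothing$ is tight,
$\nu_j\cost\varnothing=0$ for some $j$. For each $k$, the measure $\nu_j$ is
a limit of the point masses at $(j,n)$ with $n\in Y$ and $n>k$. Tightness of
$C_{\{j\mapsto e\},\varnothing}$ gives such an $n$ with $x_j(n)=e$, for
each $e<2$. If $x$ belonged to $M$, then $M$ would contain an infinite set
split by no $x_j$.
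\end{proof}

Thus the layers of a condition carry distinct sequences, and they are
well-ordered by rank. We speak of lower and higher layers. By
elementarity, an extension of the lowest layer is again lowest.

\begin{lemma}[Closure]\label{lem:closed}
If $\mathcal K\subseteq\PP$ is countable and downward directed, then
$\inf\mathcal K$ is a condition below every member of $\mathcal K$. Every
test of one of its layers is the image of a test $\theta$ of a layer
occurring in $\mathcal K$, and its set $\Yc$ is the union of the sets $\Yc$
of the intermediate images of $\theta$.
\end{lemma}
\begin{proof}
A countable direct limit of iterates of a ground is a ground. The
embeddings fix hereditarily countable sets, so $G$, $H$, $\Bc^\ell$ and
$\Uc^\ell$ pass to their unions. Thus the limits are layers, and
\eqref{eq:narrow} holds for the limit embeddings. This gives the
statement about tests. A promise is avoidable at all sufficiently
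strong members of $\mathcal K$, so it is avoidable at the limit. Since $H$
passes to its union, the operation $\ell\mapsto\ell^-$ commutes with the
limit. This gives (P1).
\end{proof}

In particular, $\PP$ is $\sigma$-closed and each $\ell^-$ is a condition.
Call a condition \emph{bare} if each promise is finite or belongs to
$\Bc^\ell$ for one of its layers. Call a family $\langle\mu_d\rangle$ of
atomic measures \emph{$u$-null} if $\lim_u\mu_d(B')=0$ for all
$B'\in\Bc^\ell$.

\begin{lemma}\label{lem:avoid}
Let $B$ be avoidable for $\ell$.
\begin{enumerate}
\item Every subset of $B\cup B'$, where $B'\in\Bc^\ell$, is avoidable for
$\ell$.
\item $B$ is avoidable at $\ell^-$.
\item For all $\eps$ and $w$, every ultrafilter $u$ of $M$ extends to a
filter $\Gc$ that controls $C_{\eps,w}$ and has $\lim_\Gc\mu_d(B)=0$ for all
$u$-null families on $w\times\N$.
\end{enumerate}
Consequently, suppose that $B$ is avoidable at a bare condition. We still
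have a condition after adding as promises countably many sets almost
contained in $B$ and closing under finite unions.
\end{lemma}
\begin{proof}
For (1), a test remains a test when it is restricted to the pairs with
$\mu(B')<\eta$.

For (2), let $\theta$ be a test of a layer of $\ell^-$. Then
$\Yc_\theta\in M$, and each member of $\Bc^\ell$ passes $\theta$. Hence
$\{0\}\times\Yc_\theta$ gives a test of $\ell$ with $\nu=0$, and so $B$
passes $\theta$. Using the point masses on a tail of $\{o\}\times\N$ in the
same way shows that the sections of $B$ are coinfinite.

Item (3) is Lemma~\ref{lem:control}(2).

For the last assertion, let $B'\in\Bc^\ell$ for a layer $\ell$ of the
condition. By (P1), $B'\in\Bc^{\ell'}$ for all higher layers $\ell'$. So
$B\cup B'$ is avoidable for $\ell$ and the higher layers by (1), and for the
lower ones by (2).
\end{proof}

Let $\Bc$ be the set of promises of a condition of height $\delta$. Let
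$\CC(\Bc)$ consist of the triples $(F,B,e)$ with
$F\subseteq\Sigma_\delta\times\N$ finite, $B\in\Bc$, and
$e\in\delta^{<\N}$. Put $(F',B',e')\le(F,B,e)$ if all three coordinates
grow and $(F'\setminus F)\cap B=\varnothing$. Given a sufficiently generic
filter, let $S^*$ be the union of the first coordinates, and put
$B^*=(\Sigma_\delta\times\N)\setminus S^*$.

\begin{lemma}\label{lem:union}
The set $B^*$ almost contains each member of $\Bc$ and has coinfinite
sections. If each member of $\Bc$ passes $\theta$, then so does $B^*$,
provided the filter meets countably many dense sets defined from
$\Yc_\theta$.
\end{lemma}
\begin{proof}
Given $(F,B,e)$ and $\eta>0$, take $\mu\in\Yc_\theta$ with $\mu(B)<\eta$. Add
to $F$ a finite set, disjoint from $B$, outside which $\mu$ has mass below
$\eta$. The other assertions are immediate by density.
\end{proof}

We can form the tests of $\ell$ in a generic extension of $M$, keeping
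$x$, $\Dc$, $\Bc^\ell$ and the regions. Lemmas~\ref{lem:avoid}(3)
and~\ref{lem:union} hold for these tests with the same proofs.

\begin{lemma}[Random reals]\label{lem:random}
Let $B$ be avoidable for $\ell$, and let $I\in M$. Suppose that $z\in2^I$ is
generic for the measure algebra over a transitive model of ZFC
containing $\ell$ and $B$. Then $B$ passes all tests formed in $M[z]$.
\end{lemma}
\begin{proof}
Suppose that an event $b$ of the larger model forces that $B$ fails the
test $(\eps,w,\dot\Fc,\dot\nu,c)$, where the names are in $M$. We may
assume that a bound on the masses and the approximation property of
$\dot\Fc$ are forced outright. Write $C=C_{\eps,w}$. After shrinking $b$,
there is $\eta>0$ such that $b$ forces $\dot\nu\cost C<c-\eta$ and
\[
 \nu'\cost C+(c/\eta)\mu(B)\ge c\qquad\text{for all }(\nu',\mu)\in\dot\Fc.
\]
Choose a clopen $b_0\subseteq2^I$ in which $b$ has relative measure close to
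$1$. In $M$, take expectations conditional on $b_0$ of $\dot\nu$ and of all
names for members of $\dot\Fc$. We obtain $\bar\nu$ and $\bar\Fc$, which have
the approximation property by fullness. Expectation commutes with atomic
parts and with the directed supremum over $\Dc$. Therefore
$\bar\nu\cost C<c-2\eta/3$, whereas
$\nu'\cost C+(c/\eta)\mu(B)>c-\eta/3$ on $\bar\Fc$. So $B$ fails a test
in $M$.
\end{proof}

\section{Preparation and selection}\label{sec:steps}

We construct two ways of advancing all layers of a condition at once.
The construction is by induction along the stack, and the statement is
arranged to survive limit levels.

\subsection{Step setup}

Fix a condition of height $\delta$. List its layers from the bottom as
$\ell_\lambda$, for $1\le\lambda<\Lambda$, with models $M_\lambda$. For
$1\le\lambda\le\Lambda$, \emph{level $\lambda$} is the set of layers with
index below $\lambda$. Thus level $1$ is empty.

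A \emph{selection} depends on a \emph{request}
$\rho=(\gamma,\langle b_i,j_i:i\in\N\rangle)\in M_1$. Here
$\gamma<\delta$, the $b_i$ are pairwise disjoint finite sets, $j_i\in b_i$,
and $\{j_i:i\in\N\}\in\Uc^{\ell_1}$. For $s\in\N^{<\N}$, let $\rho(s)$ be the
slot $(\gamma,s,\langle b_i,j_i:i<|s|\rangle)$. The \emph{output} of a
selection is a sequence $A\in\N^\N$.

A \emph{preparation} depends on a point $z\in2^{\Lambda\times\N}$. Write
$z\rs\lambda$ for its restriction to $\lambda\times\N$, and $z_\lambda$ for
its row with index $\lambda$. For finite $v$, let $z+v$ be obtained by
flipping $z$ on $v$. A set $B$ with coinfinite sections is
\emph{$z$-avoidable at level $\lambda$} if, for $1\le\alpha<\lambda$, the
point $z\rs\alpha$ is random over $M_\alpha$ and $B$ passes the tests of
$\ell_\alpha$ formed in $M_\alpha[z\rs\alpha]$. We require that
$\varnothing$ be $z$-avoidable at level $\Lambda$, and then call $z$
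\emph{admissible}. Finite flips preserve this. By Lemma~\ref{lem:random},
an avoidable set is $z$-avoidable for almost every $z$.

For admissible $z$, define increasing proper filters $\Hc^\lambda_z$ on
$\N$, each depending only on $z\rs\lambda$. Start with the cofinite filter,
and take unions at limits. Every $z\rs\lambda$ that is random over
$M_\lambda$ is admissible for level $\lambda$, by Lemma~\ref{lem:random}. So
$M_\lambda$ has a least name, of hereditary size $\delta$, for an
ultrafilter extending $\Hc^\lambda_z$. Let $W_z$ be its value. Let
$\Hc^{\lambda+1}_z$ be the least filter extending $W_z$ that controls, over
$M_\lambda[z\rs\lambda]$, all the sets $C_{z_\lambda\rs k,\varnothing}$ of
$\ell_\lambda$. It is proper by Lemma~\ref{lem:control}, since these sets
are tight and increase with $k$.

The output of a preparation at level $\lambda$ is a nondecreasing sequence
$A$ of finite sets with union $\lambda\setminus\{0\}$. For a slot
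$o=(\delta,s,\langle b_i,j_i\rangle)$ put
\[
 \Boxx_A(o)=\Bigl\{\bigcup_{i<|s|}T_i\times b_i:T_i\subseteq A(i)\Bigr\}.
\]
This depends only on $A\rs|s|$.

We shall define a space $\Xc_\lambda$ of outcomes of the step. Each
$\xi\in\Xc_\lambda$ will have a condition $p_\xi$ and an output $A_\xi$.

\begin{definition}
A \emph{demand at level $\lambda$} is one of the following. In both cases
$B\subseteq\Sigma_\delta\times\N$.
\begin{enumerate}
\item In a selection, it consists of a set $B$ avoidable for level
$\lambda$ and a function $g:\N^{<\N}\to\N$. An outcome $\xi$ with output
$A$ \emph{meets it beyond $s$} if $s\subseteq A$, the set $B$ is avoidable
at $p_\xi$, and
\begin{equation}\label{eq:obey}
 A(n)\ge g(A\rs n),\qquad(\rho(A\rs n),A(n))\notin B\qquad(n\ge|s|).
\end{equation}
\item In a preparation, it consists of a set $B$ that is $z$-avoidable at
level $\lambda$, and an $\Hc^\lambda_{z+v}$-positive set
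$X_{o,v}\subseteq\N$ for each slot $o$ of date $\delta$ and each finite
$v\subseteq\lambda\times\N$. An outcome $\xi$ with output $A$ \emph{meets it
beyond $s$} if $s\subseteq A$ and the set
\[
 B^A=B\cup\Bigl\{(o,n):o\text{ has date }\delta,\
 n\notin\bigcup_{v\in\Boxx_A(o)}X_{o,v}\Bigr\}
\]
is avoidable at $p_\xi$.
\end{enumerate}
For a basic open set $O\subseteq\Xc_\lambda$, the pair $(O,s)$ is
\emph{free} if every demand is met beyond $s$ by a point of $O$.
\end{definition}

\begin{theorem}\label{thm:step}
Fix a request or an admissible $z$. For $1\le\lambda\le\Lambda$, there are
Polish spaces $\Xc_\lambda$ and commuting restriction maps
$\xi\mapsto\xi\rs\alpha\in\Xc_\alpha$ with the following properties. Each
$p_\xi$ is a bare condition of height above $\delta$ that contains
extensions of all layers of level $\lambda$, and
$p_\xi\le p_{\xi\rs\alpha}$. The output of $\xi\rs\alpha$ is $A_\xi$ in a
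selection, and $\langle A_\xi(n)\cap\alpha:n\in\N\rangle$ in a preparation.
Moreover:
\begin{enumerate}[label=(\alph*)]
\item $\Xc_\lambda$ is a $G_\delta$ subset of a countable product of
countable discrete sets. Its coordinates include those of $A_\xi$ and of
each $\xi\rs\alpha$. The relation ``$B$ is avoidable at $p_\xi$'', for
$B\subseteq\Sigma_{\delta+1}\times\N$, is $G_\delta$ in $(\xi,B)$.
\item If $\xi\in O$ and $O$ is basic open, then $(O,s)$ is free for
arbitrarily long $s\subseteq A_\xi$.
\item If $(O,s)$ is free at level $\alpha<\lambda$, then it remains free
when $O$ is replaced by its preimage in $\Xc_\lambda$.
\item If $\lambda\ge2$, the lowest model of $p_\xi$ contains $A_\xi$ in a
selection, and $z_0$ in a preparation.
\end{enumerate}
\end{theorem}

The definitions below are absolute. A transitive model of ZFC in which
level $\lambda$ and $\rho$ or $z\rs\lambda$ are hereditarily countable has
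codes for the sets in (a), and computes $p_\xi$ from $\xi$.

At level $1$, an outcome is just an output. Its condition has height
$\delta+1$, no layers, and only finite promises. The assertions hold
because avoidable sets have coinfinite sections and each $X_{o,v}$ is
infinite. The rest of the section carries out the induction.

\subsection{Limit levels}

Let $\lambda$ be a limit. A point of $\Xc_\lambda$ consists of an output and
a coherent sequence of points $\xi\rs\alpha\in\Xc_\alpha$ whose outputs
agree with it as the theorem requires. Put
$p_\xi=\inf_{\alpha<\lambda}p_{\xi\rs\alpha}$.

We use the following feature of the successor construction. The
condition $p_{\xi\rs(\alpha+1)}$ consists of a top layer $\ell'_\alpha$ over
a condition $q_\alpha=(\ell'_\alpha)^-\le p_{\xi\rs\alpha}$. Both $q_\alpha$
and $\xi\rs\alpha$ are values of names for one of countably many Laver
forcings, and each sentence of that forcing language holds on a clopen
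subset of $\Xc_{\alpha+1}$.

We have $p_\xi=\inf_\alpha q_\alpha$. By Lemma~\ref{lem:closed}, $B$ is
avoidable at $p_\xi$ if and only if the following \emph{requirement} holds
for every $\alpha$, every name at stage $\alpha$, and every rational
$\eta>0$:
\begin{quote}
If the name denotes a layer of $q_\alpha$ together with a test $\theta$ of
it, then there are $\alpha'>\alpha$ and a finite set $F$ disjoint from $B$
such that the set $\Yc$ of the image of $\theta$ in $q_{\alpha'}$ has a
member with mass below $\eta$ outside $F$.
\end{quote}
For fixed $\alpha'$ and $F$, the existence of that member is a sentence of
the forcing language at stage $\alpha'$. So each requirement is open,
which proves (a). If $B$ is avoidable at $p_{\xi\rs(\alpha'+1)}$, then every
requirement with $\alpha<\alpha'$ is witnessed by this $\alpha'$.

To prove (c), let $(O_0,s_0)$ be free at level $\alpha_0$, and fix a demand
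at level $\lambda$. It restricts to a demand at every lower level.
Enumerate the requirements. Choose successor ordinals
$\alpha_1<\alpha_2<\cdots$ above $\alpha_0$ and cofinal in $\lambda$, with
$\alpha_{n+1}-1$ above the stage of the $n$th requirement. Fix complete
metrics on the spaces $\Xc_{\alpha_n}$.

Suppose that $(O_n,s_n)$ is free at level $\alpha_n$. By the induction
hypothesis (c), some $\xi_{n+1}\in\Xc_{\alpha_{n+1}}$ over $O_n$ meets the
demand beyond $s_n$. Choose a basic neighborhood $O_{n+1}$ of $\xi_{n+1}$
such that:
\begin{itemize}
\item it lies over $O_n$, and all its outputs extend $s_n$;
\item its images in $\Xc_{\alpha_0},\dots,\Xc_{\alpha_n}$ have diameter
below $2^{-n}$;
\item throughout $O_{n+1}$, the $n$th requirement is vacuous or is witnessed
by one finite set $F$.
\end{itemize}
By (b), choose $s_{n+1}\subseteq A_{\xi_{n+1}}$, longer than $s_n$, with
$(O_{n+1},s_{n+1})$ free. In a preparation, take it long enough to
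determine $B^A\cap F$.

The restrictions of the $\xi_n$ converge at every level. Together with
$A=\bigcup_ns_n$, their limits form a point of $\Xc_\lambda$. Basic open
sets are closed, so this point lies over every $O_n$. It meets the demand
beyond $s_0$.

For (b), a basic neighborhood of $\xi$ restricts finitely many coordinates
of $A_\xi$ and of one $\xi\rs\alpha$. In a selection, apply (b) at level
$\alpha$ and then (c). In a preparation, first choose a long
$s\subseteq A_\xi$, and increase $\alpha$ until the entries of $s$ are subsets
of $\alpha$. Then argue in the same way, noting that shortening the
sequence in a free pair of a preparation leaves the pair free.

\subsection{Successor levels: the outcomes}

Let $\ell=\ell_\lambda$, with model $M=N[G][H]$. Let $\iota:N\to N'$ be the
ultrapower map, and put $\kappa'=\iota(\delta)$. In a selection, put
$\bar M=M$ and $K=N'[G][H]$. In a preparation, adjoin $z\rs\lambda$ to both
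models. The models $K\subseteq\bar M$ have the same subsets of $\delta$. In
particular, $K$ contains $\ell^-$ and $\CC=\CC(\Bc^\ell)$.

Forcing with $\CC$ makes level $\lambda$ hereditarily countable. By
Lemma~\ref{lem:union}, the set $B^*$ given by a $K$-generic filter is
avoidable for level $\lambda$. In a preparation it is $z$-avoidable there,
because Lemma~\ref{lem:random} applies to each member of $\Bc^\ell$, with
$M$ as the larger model.

An \emph{inner tree} is an ultrafilter tree in $K$ of the following form.
An \emph{ordinary move} is a pair $(q,a)\in\CC\times\N$, where $q$ extends
the last member $(F,B,e)$ of $\CC$ played so far. For every
$B'\in\Bc^\ell$, every dense open subset of $\CC$, and every $k$, most
ordinary moves have $q\le(F,B\cup B',e)$, $q$ in that dense set, and $a>k$.
\begin{itemize}
\item In a selection, all moves are ordinary. The tree comes with a
sequence $s_0$. The \emph{sequence of a node} is $s_0$ followed by the
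integers played. If this sequence is $s$ and $B'\in\Bc^\ell$, then most
moves also have $(\rho(s),a)\notin B'$.
\item In a preparation, the integers played are $a_0<a_1<\cdots$. Move $2k$
is ordinary and has $|e|>k$. Through a fixed surjection in $K$, the value
$e(k)$ codes a \emph{label} $(o,v)$, where $o$ has date $\delta$ and
$v\subseteq\lambda\times\N$ is finite. Move $2k+1$ is just an integer, and
its ultrafilter is $W_{z+v}$.
\end{itemize}
A generic branch yields a $K$-generic filter on $\CC$, hence sets $S^*$ and
$B^*$. In a preparation it also yields the sets
\begin{align*}
 E_{o,v}&=\{a_{2k+1}:\text{the $k$th label is }(o,v)\},\\
 Z_o&=\bigcup\{[a_{2k},a_{2k+2}):\text{the $k$th label has slot }o\}.
\end{align*}
Each $E_{o,v}$ is an infinite pseudo-intersection of $W_{z+v}$. Thus
$(B^*,\langle E_{o,v}\rangle)$ is a demand at level $\lambda$.

An \emph{inner plan} is an inner tree with a name $\dot\zeta\in K$ for a
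point of $\Xc_\lambda$ such that the following is forced. In a selection,
$A_\zeta$ is the union of the sequences of the nodes on the branch, and
$B^+=B^*$ is avoidable at $p_\zeta$. In a preparation, the set
$B^+=(B^*)^{A_\zeta}$ defined from the demand
$(B^*,\langle E_{o,v}\rangle)$ is avoidable at $p_\zeta$.

\begin{claim}\label{clm:plan}
If $(O,s)$ is free at level $\lambda$, some inner plan forces
$\dot\zeta\in O$ and $s\subseteq A_{\dot\zeta}$. In a selection, it can be
chosen with $s_0=s$.
\end{claim}
\begin{claimproof}
In a preparation, take any inner tree. For every generic branch, a
suitable $\zeta$ exists by freeness. It exists in the generic extension of
$K$ by $\Sigma^1_1$ absoluteness.

In a selection, work in a $\CC$-generic extension of $K$. Consider the
analytic set of outputs $A_\zeta\supseteq s$ such that $\zeta\in O$, the set
$B^*$ is avoidable at $p_\zeta$, and
$(\rho(A_\zeta\rs n),A_\zeta(n))\in S^*$ for all $n\ge|s|$. By freeness and
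absoluteness, for every $g$ this set has a member $A$ with
$A(n)\ge g(A\rs n)$ for all $n\ge|s|$. An analytic set with this property
contains all branches of a tree with stem $s$ in which every node
extending $s$ has infinitely many successors~\cite{Miller}. Let $\dot L$
name such a tree.

At a node with sequence $s'$, allow the ordinary moves $(q,a)$ with
$q\Vdash s'^\frown a\in\dot L$. It is forced that infinitely many $a$ are
successors of $s'$, that they satisfy $(\rho(s'),a)\in S^*$, and that
$S^*\cap B'$ is finite for each $B'\in\Bc^\ell$. So the sets required in the
ultrafilter have the finite intersection property. The integers on a
generic branch form a branch of $L$. By Shoenfield absoluteness between
the two generic extensions of $K$, this branch lies in the analytic set.
\end{claimproof}

Complete an inner plan in $\bar M$ as follows. Attach to the ordinary moves
decreasing conditions in $\Col(\omega,\chi)$, where $\chi$ is large enough to
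make $V^{N'}_{\kappa'+\omega}$ countable. Use ultrafilters that project onto
the inner ones and concentrate on each dense open subset of this
collapse. Call the resulting tree $T$. An $\bar M$-generic branch $\bd$ of
$T$ projects to a $K$-generic branch $\bd_0$ of the inner tree.

The model $K[\bd_0]$ is an extension of $N'[G]$ by a forcing of size below
$\kappa'$. By the absorption property of the L\'evy collapse,
$\bar M[\bd]$ contains an $N'$-generic
$G'\subseteq\Col(\omega,{<}\kappa')$ that extends $G$ and has
$K[\bd_0]\subseteq N'[G']$. Add $B^+$ and the members of $\Bc^\ell$ to the
promises of $p_\zeta$. By Lemma~\ref{lem:avoid}, this gives a condition below
$\ell^-$. In $\bar M[\bd]$, choose an $N'[G']$-generic filter $H'$ containing
it. Since $H\subseteq H'$, the map $\iota$ lifts to
\[
 \iota:M\longrightarrow M'=N'[G'][H']\subseteq\bar M[\bd].
\]
A \emph{plan} consists of an inner plan, such a tree $T$, and names for such
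$G'$ and $H'$. In a preparation it also includes a number $m$. There are
countably many plans, since they belong to $\bar M$.

We define a layer $\ell'$ with model $M'$ and the same sequence $x$. All new
regions are empty and all new numbers $m_\gamma$ are $0$, except as
specified now.

In a preparation, use the sets $Z_o$ above for date $\delta$, and put
$m_\delta=m$ and $D^*=\varnothing$. The output is obtained by adding
$\lambda$ to $A_\zeta(n)$ for all $n\ge m$.

In a selection, the output is $A=A_\zeta$. With $\gamma$ the date of the
request, put
\[
 J=\{j_i:i\ge m_\gamma\},\qquad
 Z=\bigcup_n\bigl(Z_{\rho(A\rs n)}\cap[0,A(n+1))\bigr),\qquad
 D^*=P_0\cap\bigl((\N\setminus J)\times Z\bigr).
\]
In both cases let $\Dc'$ be generated by $\Dc$ and $D^*$. Then (L4) holds,
because $J\in\Uc^\ell\subseteq\Uc^{\ell'}$.

\begin{claim}
The layer $\ell'$ extends $\ell$.
\end{claim}
\begin{claimproof}
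It remains to check \eqref{eq:narrow} in a selection. Let $\nu\in M$ be
diffuse. The sets
\[
 Q_s=P_0\cap\Bigl(\N\times\bigcup_{s'\supseteq s}Z_{\rho(s')}\Bigr)
\]
form a family in $M$. For fixed $s$, the sets $Q_{s^\frown a}$ are pairwise
disjoint, so $\nu(Q_{s^\frown a})\to0$ as $a\to\infty$. By genericity,
$\nu(Q_{A\rs n})\to0$. Each set $D^*\setminus Q_{A\rs n}$ is finite, since
points $(j,k)$ of $P_0$ have $j<k$. Hence $\iota(\nu)(D^*)=0$.
\end{claimproof}

We now use Section~\ref{sec:tight} with the model $\bar M$, the family
$\Dc$, and $P=P_0\cup(\Sigma_{\delta+1}\times\N)$. A point $\xi$ of
$\Xc_{\lambda+1}$ consists of a plan and a point of its space $\Rc(T)$ for
which $\varnothing$ is avoidable for $\ell'$. We also record
$\xi\rs\lambda=\zeta$ and the output as coordinates. They are continuous
functions of the rest by Lemma~\ref{lem:cont}. Let $p_\xi$ be $(\ell')^-$
with $\ell'$ added on top. It is a bare condition by
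Lemma~\ref{lem:avoid}(1).

Marking values computed with $\Dc'$ by a prime, we have
\begin{equation}\label{eq:newcost}
 \nu\cost C'=(\nu\rs(P_0\setminus D^*))\cost C
 +\nu(D^*)-\nu\at(D^*\setminus C).
\end{equation}
Every measure of $M'$ extends to one of $\bar M[\bd]$, and this does not
change these values. By Lemma~\ref{lem:cont}, the values
$\nu\cost{C_{\eps,w}}'$ and $\mu(B)$ of named measures are continuous in
$(\xi,B)$. Quantifying over names shows that avoidability for $\ell'$ is a
$G_\delta$ relation. By Lemma~\ref{lem:avoid}(2), it is equivalent to
avoidability at $p_\xi$. This proves (a). Property (d) follows from the
case $\lambda=1$, since $K[\bd_0]\subseteq M'$.

\subsection{Successor levels: meeting a demand}

Fix a plan, a node $t_0\in T$, and a demand at level $\lambda+1$. In a
selection, let $T'$ consist of the nodes comparable with $t_0$ whose moves
after $t_0$ obey \eqref{eq:obey}. In a preparation, let $T'$ consist of all
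nodes comparable with $t_0$. We define countably many pairs $(C,\dot V)$
and show that they are served.

Let $F_t$ be the first coordinate of the last member of $\CC$ played in $t$.
Since $\Bc^\ell$ contains all finite sets, $t$ purely forces exactly the
points of $F_t$ into $S^*$. Moreover, for every family
$\langle\nu_d\rangle$ and every finite $w\subseteq\Sigma_\delta$,
\begin{equation}\label{eq:null}
 \text{the family }
 \nu_d\rs\bigl((F_{t^\frown d}\setminus F_t)\cap(w\times\N)\bigr)
 \text{ is $u_t$-null}.
\end{equation}

\smallskip\noindent\emph{Selection.}
For each $\eps$ and each finite $w\subseteq\Sigma_\delta$, put
\[
 C=C_{\eps,w}\cup\bigl(B\cap(w\times\N)\bigr),\qquad
 V=(P_0\setminus D^*)\cup S^*.
\]
The set $C\cap V_t$ is almost contained in $C_{\eps,w}$, so it is tight.

Let $t$ have sequence $s$, and put $o=\rho(s)$. Assume that $t$ is long
enough that $J\cap\dom\eps\subseteq J_o$. Take the filter
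$\Gc\supseteq u_t$ given by Lemma~\ref{lem:avoid}(3) for $\eps$ and
$w\cup\{o\}$. The point masses at $(o,a)$ form a $u_t$-null family. Hence
$\Gc$-most moves stay in $T'$.

For a move $d$, the node $t^\frown d$ purely forces each point of $Z_o$ into
$Z$, because the next integer tends to infinity. So if
$(j,n)\in C\cap V_{t^\frown d}$ and $n\in Z_o$, then $j\in J$, and therefore
$j\in J_o$. That is,
\[
 C\cap V_{t^\frown d}\cap P_0\subseteq C_{\eps,w\cup\{o\}}.
\]
Now \eqref{eq:served} follows on $P_0$ from Lemma~\ref{lem:control}(1), and
on $w\times\N$ from \eqref{eq:null}. Taking $\eps=w=\varnothing$ shows that
$(\varnothing,\check P)$ is served at every node extending $t_0$.

\smallskip\noindent\emph{Preparation.}
Fix $\eps$ and a finite set $w=w_0\cup w_1$, where
$w_0\subseteq\Sigma_\delta$ and the slots of $w_1$ have date $\delta$. Also
fix a possible initial segment $\sigma$ of the output, long enough to
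determine their boxes. Let $B^\sigma\subseteq w\times\N$ be the part of $B^A$
that it determines, and put $C=C_{\eps,w_0}\cup B^\sigma$. Let $V$ consist
of:
\begin{itemize}
\item the points $(j,n)\in P_0$ such that $j\in J_o$ whenever $o\in w_1$ and
$n\in Z_o$;
\item the points of $S^*$;
\item the points $(o,n)$ with $o\in w_1$ and $n\in E_{o,v}$ for some
$v\in\Boxx_\sigma(o)$ contained in $\lambda\times\N$.
\end{itemize}
A point of the third kind is in $V_t$ only if $n$ has already been played.
So $C\cap V_t$ is almost contained in $C_{\eps,w_0}$, and is tight over
$\bar M$.

Call $t$ \emph{special} if it has odd length and its current label $(o,v)$
has $o\in w_1$ and $v\in\Boxx_\sigma(o)$. At any other node, no point of the
third kind is added. There \eqref{eq:served} follows from
Lemma~\ref{lem:avoid}(3) for $\eps$ and $w_0$, together with
Lemma~\ref{lem:control}(1) and \eqref{eq:null}. This also covers
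$(\varnothing,\check P)$.

Let $t$ be special. Each element of $J_o$ lies in its own block $b_i$ with
$i\ge m$. So there is a union $b$ of these blocks such that
$y=z_\lambda+b$ agrees with $\eps$ on $J_o\cap\dom\eps$. Put
$v'=v\cup(\{\lambda\}\times b)$. Then $v'\in\Boxx_\sigma(o)$. Let $\Gc$ be
generated by $\Hc^{\lambda+1}_{z+v'}$ and $X_{o,v'}$. This filter is proper,
extends $u_t=W_{z+v}$, and controls every $C_{y\rs k,\varnothing}$.

For $a\in X_{o,v'}$, the only point outside $P_0$ by which $V_{t^\frown a}$
differs from $V_t$ is $(o,a)$, and this point is not in $C$. The node
$t^\frown a$ purely forces into $Z_o$ every integer above the last integer
of $t$. Thus, for $k$ above $\dom\eps$, the set
$C\cap V_{t^\frown a}\cap P_0$ is contained in the union of
$C_{y\rs k,\varnothing}$ and a finite set independent of $a$.
Lemma~\ref{lem:control}(1) gives \eqref{eq:served}.

\smallskip
In both cases, Lemma~\ref{lem:preserve} shows that all the sets $C\cap V$
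are tight over $\bar M[\bd]$ for comeager many points of $\Zc$.

\begin{claim}\label{clm:meet}
At such a point, the set $B'$ is avoidable for $\ell'$, where $B'=B$ in a
selection and $B'=B^A$ in a preparation.
\end{claim}
\begin{claimproof}
Let $(\eps,w,\Fc,\nu,c)$ be a test of $\ell'$. The slots not considered
above have empty regions and carry no points of $B'$, so we may delete
them from $w$. Take the corresponding pair $(C,V)$, with
$\sigma\subseteq A$ in a preparation.

Work in $\bar M[\bd]$. Extend each measure $\nu'$ occurring in $\Fc$ to this
model. Take an ultrafilter on $\Fc$ along which $\nu'\to\nu$ on the sets of
$M'$, and $\mu(B'')\to0$ for every $B''\in\Bc^{\ell'}$. Extend it to a filter
$\Gc$ controlling $C\cap V$.

The limit of the measures $\mu$ is diffuse and vanishes on $P_0$. Hence
$\mu(B'\cap V)\to0$ along $\Gc$. Also
$(w\times\N)\setminus V\subseteq B^+\in\Bc^{\ell'}$. Therefore
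$\mu(B')\to0$.

On $P_0\setminus D^*$, the set $C\cap V$ equals the set $C_{\eps,w}$ of
$\ell'$. So $\Gc$ controls the first term in \eqref{eq:newcost}. The
remaining two terms together are upper semicontinuous in the measure.
Consequently
$\limsup_\Gc\nu'\cost{C_{\eps,w}}'\le\nu\cost{C_{\eps,w}}'<c$, and $B'$
passes the test.
\end{claimproof}

In particular, such a point belongs to $\Xc_{\lambda+1}$. To prove (b), take
for $t_0$ a long node on the branch of $\xi$. In a selection, let $s$ be its
sequence. In a preparation, first shrink the neighborhood so that it
fixes a given $s\subseteq A_\xi$. By Lemma~\ref{lem:preserve}(1), the
neighborhood meets $\Zc$. By the Baire category theorem and
Claim~\ref{clm:meet}, it contains a point meeting the demand beyond $s$. To
prove (c), use the plan of Claim~\ref{clm:plan}, with $m\ge|s|$ in a
preparation, and take $t_0=\varnothing$. Lower levels follow by composing
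preimages. This completes the proof of
Theorem~\ref{thm:step}.\hfill$\square$

\medskip
By (c) with $\alpha=1$, every demand is met beyond the empty sequence. The
promises of a given condition are almost contained in a single avoidable
set, by Lemma~\ref{lem:union}. So they can be restored after a step, by
Lemma~\ref{lem:avoid}. Using preparations and Lemma~\ref{lem:closed}, we see
that every condition has extensions of arbitrarily large countable
height.

\section{Deciding a set in the lowest model}\label{sec:decide}

A preparation makes a set $X$ available at a slot when $X$ is positive at
every point of the box of that slot. We now find a request all of whose
slots have this property.

\begin{lemma}[Random blocks]\label{lem:blocks}
Let $\Lambda$ be countable, and let $F\subseteq2^{\Lambda\times\N}$ be Borel.
Almost every $z\in F$ has the following property. For every nondecreasing
sequence $A$ of finite subsets of $\Lambda$, there is $g:\N^{<\N}\to\N$ such
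that, if $m_k\ge g(m_0,\dots,m_{k-1})$ for all $k$, then
$m_0<m_1<\cdots$ and the following holds for a set of $r\subseteq\N$ of
positive measure. For $e<2$ and $r'\in\{r,\N\setminus r\}$, the sets
\[
 b_i=r'\cap[m_{2i+e},m_{2i+e+1})
\]
are nonempty, and $z+\bigcup_{i<k}T_i\times b_i\in F$ for all $k$ and all
$T_i\subseteq A(i)$.
\end{lemma}
\begin{proof}
For finite $T\subseteq\Lambda$, let $\varphi_{T,m,m'}(z)$ be the proportion
of sets $b\subseteq[m,m')$ with $z+T\times b\in F$. By the reverse martingale
theorem, as $m'\to\infty$ this converges almost everywhere to the
conditional expectation of $1_F$ on the sets invariant under all finite
flips $T\times b$ with $b\subseteq[m,\infty)$. These $\sigma$-algebras
increase with $m$ and generate the Borel sets. Hence
\[
 \lim_m\lim_{m'}\varphi_{T,m,m'}=1_F
\]
almost everywhere. Take $z\in F$ such that this holds at every finite flip
of $z$, for every $T$.

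Put $m_{-1}=0$ and $\eta_k=2^{-k-5-(k+1)|A(k)|}$. We want
$m_{k+1}>m_k+k+5$ and
\[
 \varphi_{T,m_k,m_{k+1}}(z+v)>1-\eta_k
\]
whenever $T\subseteq A(k)$, $v\subseteq A(k)\times m_{k-1}$ and $z+v\in F$.
This holds if $m_k$ is large in terms of $m_{k-1}$, and $m_{k+1}$ is large in
terms of both. That defines $g$.

Choose $r$ at random and reveal the blocks in order. Suppose that the
earlier blocks of the same parity satisfy the conclusion. They give at
most $2^{k|A(k)|}$ points, and there are $2^{|A(k)|}$ choices of $T$. So the
block in $[m_k,m_{k+1})$ is empty or violates the conclusion with
probability below $2^{-k-4}$. Summing over $k$ and the two choices of $r'$
bounds the probability of failure by $1/4$.
\end{proof}

\begin{proposition}\label{prop:decide}
Let $p$ be a condition with at least one layer, let $X\subseteq\N$, and let
$f\in\N^\N$. There is $q\le p$ whose lowest model contains an infinite set
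not split by $X$ and a function dominating $f$.
\end{proposition}
\begin{proof}
Let $\delta$ and $\Lambda$ be as in Section~\ref{sec:steps}. Take a set $B_0$,
avoidable at $p$, that almost contains every promise. Each filter
$\Hc^\Lambda_z$ is proper. After replacing $X$ by its complement if
necessary, the Borel set
\[
 F=\{z:z\text{ is admissible and $X$ is $\Hc^\Lambda_z$-positive}\}
\]
has positive measure. Choose $z\in F$ as in Lemma~\ref{lem:blocks}, such that
$B_0$ is $z$-avoidable. We apply Theorem~\ref{thm:step} four times.

\emph{First step: prepare $X$.}
Make a preparation with $z$. Use $B_0$ in the demand, and put $X_{o,v}=X$ if
$z+v\in F$ and $X_{o,v}=\N$ otherwise. Let $A$ be the output, and put
$B=B_0^A$. Then $B$ is avoidable at the new condition. For each slot $o$ of
date $\delta$,
\begin{equation}\label{eq:available}
 z+\Boxx_A(o)\subseteq F\quad\Longrightarrow\quad
 \{n:(o,n)\notin B\}=X.
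\end{equation}
The remaining steps use $B$ in their demands, and so keep it avoidable.

\emph{Second step: choose the intervals.}
Take $g$ from Lemma~\ref{lem:blocks} for $z$ and $A$. Make a selection with
this $g$ and the request $(0,\langle\{i\},i:i\in\N\rangle)$. Its output
$\langle m_k\rangle$ belongs to the lowest model.

\emph{Third step: choose the blocks.}
Make a preparation with all sets $X_{o,v}$ equal to $\N$. Use a point $z'$
for which $B$ is $z'$-avoidable and $r=z'_0$ lies in the set of positive
measure from Lemma~\ref{lem:blocks}. The lowest model now contains the four
sequences of blocks in that lemma. Their unions partition a cofinite set.
So one sequence $\langle b_i\rangle$ has its union in the Ramsey ultrafilter
of the lowest layer. That ultrafilter then contains a selector
$\{j_i:i\in\N\}$ with $j_i\in b_i$.

\emph{Fourth step: select.}
The tuple $\rho=(\delta,\langle b_i,j_i\rangle)$ is a request, and
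\eqref{eq:available} applies to every $\rho(s)$. Make a selection whose
demand requires the output to be increasing and to dominate $f$. By
\eqref{eq:obey}, all its values lie in $X$, and it belongs to the lowest
model. Restoring the promises of $p$ gives $q$.
\end{proof}

\section{The generic extension}

From now on, assume that there is a proper class of Woodin cardinals. We
show that every family of $\aleph_1$ reals in the extension is captured by
one layer.

\subsection{Capturing dense sets}

We use two theorems of Woodin under this assumption;
see~\cite{Larson,Steel}. Every set of reals $T\in L(\R)$ is universally
Baire. Moreover, in every set-generic extension $V[G]$,
\[
 (\HC,\in,T)\prec(\HC^{V[G]},\in,T^G),
\]
where $T^G$ is the canonical interpretation of $T$. The following
consequence is a form of the $A$-iterability used in~\cite{Woodin}.

\begin{lemma}\label{lem:capture}
Let $D\subseteq\HC$ belong to $L(\R)$, and let $a\in\HC$. There is a ground
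$N$ with $a\in\HC^N$ and the following property. If $N'$ is a countable
iterate of $N$ and $G'\subseteq\Col(\omega,{<}\kappa')$ is $N'$-generic, then
$D'=D\cap\HC^{N'[G']}$ belongs to $N'[G']$, and
\[
 (\HC^{N'[G']},\in,D')\prec(\HC,\in,D).
\]
\end{lemma}
\begin{proof}
Let $T\in L(\R)$ be a set of reals coding the satisfaction relation of
$(\HC,\in,D)$. Let $\kappa$ be measurable. Take trees $S_0,S_1$ that project
to $T$ and to its complement, and whose projections remain complementary
after $\Col(\omega,{<}\kappa)$. By Woodin's second theorem, this collapse
forces that the projection of $S_0$ codes the satisfaction relation of an
expansion of $(\HC,\in)$ by one predicate.

Let $N$ be the transitive collapse of a countable elementary submodel of
$V_\chi$ containing these objects, where $\chi$ is a sufficiently large
inaccessible. Every countable iterate $N'$ embeds back into $V_\chi$ over the
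collapse map. So $N$ is a ground, and the projections of the versions of
$S_0,S_1$ in $N'$ are contained in $T$ and in its complement, respectively.
Thus $T\cap N'[G']$ belongs to $N'[G']$, and it codes the satisfaction
relation of an expansion of $\HC^{N'[G']}$. The atomic formulas show that
the predicate is $D'$.
\end{proof}

\begin{lemma}\label{lem:top}
Let $N$ be as in Lemma~\ref{lem:capture}, and let $p\in\PP\cap\HC^N$. Then $p$
has an extension whose top layer has ground $N$.
\end{lemma}
\begin{proof}
Choose generic filters $G$ and $H\ni p$. By elementarity and the remark
closing Section~\ref{sec:steps}, the heights in $H$ are cofinal in $\kappa$.
Let $x$ be Cohen generic over $N[G][H]$. Take $\Dc=\{\varnothing\}$, and let
all regions be empty.

We check that $C_{\eps,\varnothing}$ is tight. Let $\nu$ be in the closure of
$\Fc$, and let a Cohen condition be given. Extend it to a finite domain $F$
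carrying almost all of $\nu\at$. Choose $\nu'\in\Fc$ close to $\nu$ on $F$.
Then extend the condition so that $x$ agrees with $\eps$ on a finite set
carrying almost all of $\nu'^{\mathrm{at}}$ outside $F$. By density, tightness
follows. Hence $\varnothing$ is avoidable for this layer $\ell$. By
Lemma~\ref{lem:avoid}(1), adding $\ell$ on top of $\ell^-$ gives a condition
below $p$.
\end{proof}

\subsection{Conclusion}

\begin{theorem}\label{thm:main}
Let $\Gamma\subseteq\PP$ be generic over $L(\R)$. Then $L(\R)[\Gamma]$
satisfies ZFC and
$\rr=\dd=\aleph_1<\rr_\sigma=\mathfrak{hom}=2^{\aleph_0}=\aleph_2$.
\end{theorem}
\begin{proof}
The order $\PP$ is definable over $\HC$ and is $\sigma$-closed. Since $L(\R)$
satisfies dependent choice, the extension has no new reals, has the same
$\omega_1$, and satisfies dependent choice. For each sequence $x$ occurring
in $\Gamma$, let $M^x$ be the direct limit of the models carrying it. This
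model comes with a well-ordering of its reals.

\emph{Choice.}
The sequences occurring in $\Gamma$ are linearly ordered by their positions
in the stacks. Any countably many of them occur in one condition of
$\Gamma$, so this is a well-order. By Lemmas~\ref{lem:capture}
and~\ref{lem:top}, every real belongs to some $M^x$. Hence $\R$ is
well-ordered, and $L(\R)[\Gamma]$ satisfies ZFC. Each $M^x$ has size at most
$\aleph_1$ and contains all predecessors of $x$. Therefore
$2^{\aleph_0}\le\aleph_2$.

\emph{Reaping and domination.}
Let $x$ be the least sequence. By Proposition~\ref{prop:decide} and
genericity, the infinite subsets of $\N$ in $M^x$ form a reaping family, and
the functions in $M^x$ form a dominating family. So $\rr=\dd=\aleph_1$.

\emph{The $\sigma$-reaping number.}
Suppose that $p$ forces $\langle\dot Y_\alpha:\alpha<\omega_1\rangle$ to be a
sequence of infinite subsets of $\N$. Apply Lemma~\ref{lem:capture} to $p$
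and
\[
 D=\{(q,\alpha,Y):q\Vdash\dot Y_\alpha=\check Y\}.
\]
Let $q\le p$ be given by Lemma~\ref{lem:top}, and let $x$ be the sequence of
its top layer.

Fix $\alpha<\omega_1$ and a condition $q'\le q$ of height above $\alpha$. Let
$N'[G'][H']$ be the model carrying $x$ in $q'$. The conditions deciding the
value of $\dot Y_\alpha$ are dense below $p$. By Lemma~\ref{lem:capture}, those
in $\HC^{N'[G']}$ form a set in $N'[G']$ that is dense below $p$. So some
member of $H'$ forces $\dot Y_\alpha=\check Y$ for some $Y\in N'[G']$. By (P1),
$q'$ lies below every member of $H'$. By Lemma~\ref{lem:split}, some $x_j$
splits $Y$.

Thus $q$ forces that every $\dot Y_\alpha$ is split by some $x_j$. This proves
$\rr_\sigma>\aleph_1$. Since $\rr_\sigma\le\mathfrak{hom}\le2^{\aleph_0}$, the
theorem follows.
\end{proof}

By \eqref{eq:BJ}, the model also satisfies
$\operatorname{non}(\mathcal M)=\mathfrak u=\aleph_2$.

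\section{Unary stages}

A \emph{morphism} from a relation $\mathbf A$ to a relation $\mathbf B$ is a
pair of maps. One sends challenges of $\mathbf B$ to challenges of
$\mathbf A$. The other sends responses of $\mathbf A$ to responses of
$\mathbf B$, so that a correct response to the translated challenge becomes
a correct response to the original one. Let $\mathbf D$ be the relation of
eventual domination, whose norm is $\dd$.

\begin{corollary}[No number of unary stages suffices]\label{cor:stages}
In the model of Theorem~\ref{thm:main}, no finite sequential composition of
the relations $\Hom^1_m$ and $\mathbf D$ has a morphism to $\Hom^2_2$. No
regularity of the maps is assumed.
\end{corollary}
\begin{proof}
The norm of a sequential composition is the product of the norms of its
stages, and the norm of the source of a morphism is at least that of its
target~\cite[Sections~2 and~4]{BlassReductions}. The source here has norm at
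most $\aleph_1$, while the target has norm $\aleph_2$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Aubrey} J.~Aubrey, Combinatorics for the dominating and
unsplitting numbers, \emph{J. Symbolic Logic} 69 (2004), 482--498.
\bibitem{BlassReductions} A.~Blass, Reductions between cardinal
characteristics of the continuum, \emph{Contemp. Math.} 192 (1996), 31--49.
\bibitem{BlassHandbook} A.~Blass, Combinatorial cardinal characteristics of
the continuum, in \emph{Handbook of Set Theory}, Springer, 2010, 395--489.
\bibitem{Brendle} J.~Brendle, Around splitting and reaping,
\emph{Comment. Math. Univ. Carolin.} 39 (1998), 269--279.
\bibitem{Dow} A.~Dow, Two classes of Fr\'echet--Urysohn spaces,
\emph{Proc. Amer. Math. Soc.} 108 (1990), 241--247.
\bibitem{GS} M.~Goldstern and S.~Shelah, Ramsey ultrafilters and the reaping
number---$\mathrm{Con}(\rr<\mathfrak u)$, \emph{Ann. Pure Appl. Logic} 49
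(1990), 121--142.
\bibitem{Goto} T.~Goto, Borel--Tukey morphisms between Ramsey homogeneity
relations, arXiv:2609.23494, 2026.
\bibitem{JS} H.~Judah and S.~Shelah, $Q$-sets, Sierpi\'nski sets, and rapid
filters, \emph{Proc. Amer. Math. Soc.} 111 (1991), 821--832.
\bibitem{Larson} P.~B.~Larson, \emph{The Stationary Tower}, University
Lecture Series 32, Amer. Math. Soc., 2004.
\bibitem{Liu} L.~Liu, Cone avoiding closed sets, \emph{Trans. Amer. Math.
Soc.} 367 (2015), 1609--1630.
\bibitem{Mildenberger} H.~Mildenberger, No Borel connections for the
unsplitting relations, \emph{Math. Log. Quart.} 48 (2002), 517--521.
\bibitem{Miller} A.~W.~Miller, Hechler and Laver trees, arXiv:1204.5198, 2012.
\bibitem{SZ} S.~Shelah and J.~Zapletal, Canonical models for
$\aleph_1$-combinatorics, \emph{Ann. Pure Appl. Logic} 98 (1999), 217--259.
\bibitem{Steel} J.~R.~Steel, The derived model theorem, in \emph{Logic
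Colloquium 2006}, Cambridge Univ. Press, 2009, 280--327.
\bibitem{Woodin} W.~H.~Woodin, \emph{The Axiom of Determinacy, Forcing Axioms,
and the Nonstationary Ideal}, 2nd ed., de Gruyter, 2010.
\end{thebibliography}

\end{document}
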